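\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Hn{\mathbb H^n}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Lattices with the same cusps]{Non-commensurable hyperbolic lattices with the same cusps in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cusps of a Bianchi group form the projective line over an imaginary quadratic field. We show that infinitely many pairwise non-commensurable lattices have this same set of cusps. (Long and Reid, who asked whether the cusps of a lattice determine its commensurability class, gave counterexamples in dimension two.) Indeed, every non-uniform arithmetic lattice of real hyperbolic $n$-space shares its cusps with superexponentially many commensurability classes, counted by volume. We also exhibit lattices whose rational non-cusps form finitely many orbits of special hyperbolic fixed points. An appendix bounds the number of conjugates of a lattice that contain a given group.
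\end{abstract}

\maketitle

\section{Introduction}

A.~Leutbecher's theorem \cite{Leu} on the Hecke groups of index $5$, $8$, $10$ and $12$ says that these non-arithmetic groups imitate the modular group: each point that their field of definition allows to be a parabolic fixed point is one. Arnoux and Schmidt \cite{AS} completed the proof that no other non-arithmetic Hecke group behaves so, and deduced that Veech surfaces can have non-periodic directions in the trace field. Two opposing mechanisms meet in their paper. A point defined over the field can be shown to be a cusp by a descent. It can be shown not to be one by finding a {\em special} hyperbolic element that fixes it.

Long and Reid \cite{LR} asked whether two Fuchsian or Kleinian lattices with the same cusps must be commensurable. They settled the Fuchsian case by constructing non-arithmetic lattices with cusp set $\Q\cup\{\infty\}$. To our knowledge, the question has remained open for Kleinian groups and in all higher dimensions. The examples of \cite{LR} are found among the rational points of a Teichm\"uller space, and rigidity leaves no such freedom beyond dimension two.

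We give, in every dimension, a family of lattices for which the two mechanisms are exactly complementary. The descent succeeds at each rational point that is not fixed by a special hyperbolic element, and the exceptional points can be read off from the distances between certain mirrors. Moving the mirrors apart removes all exceptions, and answers the question of Long and Reid in the negative.

\subsection{Results}

Let $n\ge 2$, and let $\Gamma_0$ be any non-uniform arithmetic lattice in the isometry group of $\Hn$.

\begin{thm}\label{main}
There is $c>0$ such that, for all large $V$, at least $V^{cV}$ pairwise non-commensurable torsion-free lattices of covolume at most $V$ have exactly the same cusps as $\Gamma_0$. These lattices are non-arithmetic, and their set of denominator primes can be any prescribed finite non-empty set.
\end{thm}

Denominator primes are defined in Subsection~\ref{subLattices}. For $n=3$ we obtain the following.

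\begin{cor}\label{corBianchi}
For every imaginary quadratic field $K$, there are infinitely many pairwise non-commensurable Kleinian groups of finite covolume whose cusp set is $K\cup\{\infty\}$.
\end{cor}

In the limiting case of the construction the cusp set is smaller, and we can still determine it.

\begin{thm}\label{thmSpecial}
The commensurator of $\Gamma_0$ contains infinitely many pairwise non-commensurable lattices $\Gamma$ with the following property. The cusp set of $\Gamma$ is that of $\Gamma_0$ with a finite, non-zero number of $\Gamma$-orbits removed, and each removed point is fixed by a hyperbolic element of $\Gamma$.
\end{thm}

\begin{rem}
We cut an arithmetic orbifold along totally geodesic hypersurfaces and turn the cuts into mirrors, whose reflections have denominator $m$. Along a billiard path aimed at a rational point, the height of that point decays as $e^{-t}$, while each bounce multiplies it by at most $m$. The descent therefore wins when the mirrors are more than $\log m$ apart. Two mirrors at distance exactly $\log m$ produce a special hyperbolic element.

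For $n\ge4$ the count in Theorem~\ref{main} is optimal up to the value of $c$. Indeed, by Burger, Gelander, Lubotzky and Mozes \cite{BGLM} there are at most $V^{c'V}$ hyperbolic $n$-manifolds of volume at most $V$. Gelander and Levit \cite{GL} obtained $V^{cV}$ commensurability classes, with no condition on cusps, by gluing pieces of non-commensurable arithmetic manifolds. We borrow from them the use of finite index subgroups of a virtually free group as gluing patterns. Our pieces all come from one arithmetic class, so we need a different argument to tell the results apart.
\end{rem}

\subsection{Outline}
Section~\ref{secBack} fixes notation and reviews earlier work. Section~\ref{secMirror} describes the lattices we use, and Section~\ref{secDescent} determines their cusps. Explicit examples, and with them the proofs of both theorems, occupy Section~\ref{secExamples}. In Section~\ref{secIntegral} we check that denominators cannot be avoided. The Appendix supplies the estimate used in counting commensurability classes.

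\section{Background}\label{secBack}

\subsection{Lattices, cusps and commensurability}\label{subLattices}
We view the isometry group $G$ of $\Hn$ as a subgroup of index two of $\mathrm O(n,1)$, and write $\covol\Gamma$ for the volume of $\Gamma\backslash\Hn$. A {\em cusp} of a discrete group is a point of $\partial \Hn$ fixed by one of its parabolic elements. We call every loxodromic isometry {\em hyperbolic}. In a discrete group, a hyperbolic element never fixes a cusp.

Two lattices are {\em commensurable} if they have $G$-conjugate subgroups of finite index. The {\em commensurator} of $\Gamma$ is the group of $g\in G$ such that $g\Gamma g^{-1}\cap\Gamma$ has finite index in both $\Gamma$ and $g\Gamma g^{-1}$. Commensurable lattices have conjugate commensurators. By Margulis \cite[Chapter IX]{Mar}, the commensurator of a non-arithmetic lattice is itself a lattice.

A prime $p$ is a {\em denominator prime} of $\Gamma$ if some element of $\Gamma$ has an eigenvalue that is not integral over the local ring $\Z_{(p)}$. The set of these primes is an invariant of commensurability.

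\subsection{Quadratic forms and rational points}
Every non-uniform arithmetic lattice is commensurable with the group of units of an isotropic rational form of signature $(n,1)$, see \cite{LM}. After scaling and a rational change of variables, the form is
\[
q(x)=-x_0x_1+x_2^2+a_3x_3^2+\cdots+a_nx_n^2\,,
\]
with positive integers $a_i$. Put $\langle x,y\rangle=q(x+y)-q(x)-q(y)$. This pairing is integral on $L=\Z^{n+1}$. We take $\Hn=\{z : q(z)=-1,\ z_0>0\}$, so that $G$ is the group of linear maps preserving $q$ and $\Hn$. Let $G_\Z$ and $G_\Q$ be its subgroups of integral and of rational matrices. It suffices to prove our theorems for $\Gamma_0=G_\Z$.

The points of $\partial\Hn$ are the isotropic lines, and a point is {\em rational} if its line is. In the upper half-space model, the line through $x$ is the point $(x_2,\sqrt{a_3}\,x_3,\dots,\sqrt{a_n}\,x_n)/x_0$. Thus for $n=3$ the rational points form $\Q(\sqrt{-a_3})\cup\{\infty\}$.

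The cusps of $G_\Z$ are exactly the rational points, and the stabilizer of each contains a group of translations of rank $n-1$. Every parabolic element of $G_\Q$ has a rational fixed point, namely the radical of $q$ on its space of fixed vectors.

We use the following classical case of the finiteness theorem of Borel and Harish-Chandra \cite[Theorem 6.9]{BHC}.

\begin{lem}\label{lemFinite}
The pairs of vectors of $L$ having a given invertible Gram matrix fall into finitely many orbits under any finite index subgroup of $G_\Z$.
\end{lem}

\subsection{Hyperplanes and reflections}
A vector $r\in L$ with $q(r)>0$ defines a hyperplane $H_r=r^\perp\cap\Hn$ and a reflection
\[
s_r(x)=x-\frac{\langle x,r\rangle}{q(r)}\,r\,.
\]
Thus $q(r)\,s_r$ is an integral matrix. For given $m$, a compact set meets $H_r$ for only finitely many $r\in L$ with $q(r)=m$. Distinct hyperplanes $H_r$, $H_{r'}$ are disjoint exactly when the right hand side below is at least $1$, and then
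\begin{equation}\label{eqDist}
\cosh\dist(H_r,H_{r'})=\frac{|\langle r,r'\rangle|}{2\sqrt{q(r)q(r')}}\,.
\end{equation}

Let $x$ be isotropic and let $z\in H_r$. Writing $x=\alpha z+\beta r+u$ with $u$ orthogonal to $z$ and $r$, we find $\beta^2q(r)\le\alpha^2$. That is,
\begin{equation}\label{eqHoro}
|\langle x,r\rangle|\le\sqrt{q(r)}\;|\langle x,z\rangle|\,.
\end{equation}
Along a unit speed ray $z(t)$ that tends to the point $x$, one has
\begin{equation}\label{eqRay}
\langle x,z(t)\rangle=e^{-t}\langle x,z(0)\rangle\,.
\end{equation}

\subsection{Dimension two: pseudomodular groups and Veech groups}
Long and Reid \cite{LR} found finitely many commensurability classes of non-arithmetic Fuchsian lattices with cusp set $\Q\cup\{\infty\}$. They cover the line by intervals on each of which some group element lowers denominators. Lou, Tan and Vo \cite{LTV} produced infinitely many classes by assembling ideal triangles. McMullen \cite{Mc1} showed that a suitably normalized lattice Veech group with real quadratic trace field has the whole projective line over that field as its cusp set. The idea of following a height along a geodesic ray is taken from his work, see also \cite{Mc2}.

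\subsection{Special hyperbolic elements}
As in \cite{LR} and \cite{AS}, a hyperbolic element of $G_\Q$ is called {\em special} if its fixed points are rational. A lattice containing such an element has rational points that are not cusps.

The converse is the difficult direction. For the Hecke groups of index $7$ and $9$, it is conjectured that every point of the trace field is a parabolic or a hyperbolic fixed point, see \cite{HMTY} and \cite{Bou}. For index $18$, Winsor \cite{Win} has found infinitely many orbits of special fixed points. Proposition~\ref{propCusps} below proves the converse for our lattices. It says nothing about the Hecke groups.

\section{Mirror lattices}\label{secMirror}

Cutting an arithmetic manifold along hypersurfaces and doubling was introduced by Agol \cite{Ag} to obtain short geodesics, and was carried out in all dimensions in \cite{BT} and \cite{BHW}. Thomson \cite{Th} observed that the resulting lattices remain in the rational group, and Mila \cite{Mila} distinguished such lattices by the denominators of their traces. We use the orbifold form of the construction, with the hypersurfaces far apart rather than close together.

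\subsection{Review of the construction}
Let $\Delta$ be of finite index in $G_\Z$. Let $R\subset L$ be a non-empty $\Delta$-invariant set on which $q$ takes a constant value $m\ge1$. We call the hyperplanes $H_r$, $r\in R$, {\em walls}, and we assume that distinct walls are disjoint. They may touch at infinity.

A {\em chamber} is the closure of a component of the complement of the walls, and its {\em faces} are the walls that it contains. Fix a chamber $P$, and let $\Delta_P$ be its stabilizer in $\Delta$. Let $W$ be the group generated by the reflections in the faces of $P$.

By Poincar\'e's theorem for reflection groups \cite[Chapter 5]{VS}, $W$ is the free product of these groups of order two. Moreover, the sets $wP$, $w\in W$, form a locally finite tiling of $\Hn$ on which $W$ acts simply transitively. We call these sets {\em tiles}, and the $W$-images of the faces {\em mirrors}. Distinct mirrors are disjoint.

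\begin{lem}\label{lemLattice}
The group $\Gamma=W\rtimes\Delta_P$ is a lattice with entries in $\Z[1/m]$, and $\covol\Gamma\le\covol\Delta$.
\end{lem}

\begin{proof}
The group $\Delta_P$ permutes the faces, and so normalizes $W$. Hence $\Gamma$ permutes the tiles, and the stabilizer of $P$ is the discrete group $\Delta_P$. Thus $\Gamma$ is discrete, with quotient $\Delta_P\backslash P$. Since $\Delta$ permutes the chambers, $\Delta_P\backslash\mathrm{int}\,P$ embeds in $\Delta\backslash\Hn$. The claim on entries holds for the generators.
\end{proof}

We call $\Gamma$ the {\em mirror lattice} of $(\Delta,R,P)$. All of its cusps are rational.

\subsection{Separated systems}
Now suppose that $m\ge2$. Walls can touch at infinity, so we cannot ask that all of them be far apart. The following condition suffices.

\begin{defin}
A pair of distinct walls $H_r$, $H_{r'}$ is {\em integral} if $s_rs_{r'}\in G_\Z$. The system $R$ is {\em separated} if distinct walls are disjoint and every non-integral pair is at distance at least $\log m$. A non-integral pair at distance exactly $\log m$ is {\em critical}.
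\end{defin}

These properties of pairs are preserved by $G_\Z$.

\begin{lem}\label{lemCongruent}
If $q(r)=q(r')=m$ and $r\equiv r' \bmod m^2L$, then $s_rs_{r'}\in G_\Z$.
\end{lem}

\begin{proof}
The integral matrices $ms_r$ and $ms_{r'}$ are congruent modulo $m^2$. Hence $s_{r'}-s_r$ is $m$ times an integral matrix. It follows that $s_rs_{r'}=1+s_r(s_{r'}-s_r)$ is integral, and it has determinant one.
\end{proof}

\section{Applying descent to the cusps of a mirror lattice}\label{secDescent}

In this section, $\Gamma$ is the mirror lattice of $(\Delta,R,P)$, and $R$ is separated.

\begin{prop}\label{propCusps}
A rational point fails to be a cusp of $\Gamma$ if and only if it is $\Gamma$-equivalent to an endpoint of the geodesic perpendicular to a critical pair of faces of $P$. All such endpoints are rational and fixed by special hyperbolic elements of $\Gamma$, and they lie in finitely many $\Gamma$-orbits.
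\end{prop}

We deduce this from three lemmas.

\subsection{Rays that stay in a tile}

\begin{lem}\label{lemTile}
If a geodesic ray lies in a single tile and tends to a rational point, then this point is a cusp of $\Gamma$.
\end{lem}

\begin{proof}
Since $W\subset G_\Q$, we may assume that the tile is $P$. Represent the point by $x\in L$, and consider the horoball
\[
B=\{z\in\Hn : |\langle x,z\rangle|<1/\sqrt m\,\}\,,
\]
which meets $P$. If a wall $H_r$ meets $B$, then the integer $\langle x,r\rangle$ vanishes, by \eqref{eqHoro}.

Place $x$ at infinity in the upper half-space. The walls meeting $B$ are then parallel vertical hyperplanes. They are permuted by the group $T$ of translations in $\Delta$, which has rank $n-1$.

If there is no such wall, then $B\subset P$, and hence $T\subset\Delta_P$. Otherwise these walls cut $B$ into slabs of bounded width, one of which is $P\cap B$. The two walls bounding this slab are faces of $P$, and the product of their reflections is a translation. In both cases $\Gamma$ contains a parabolic element fixing $x$.
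\end{proof}

\subsection{The height along a ray}
Let $x\in L$ represent a rational point that is not a cusp of $\Gamma$. Let $z(t)$, $t\ge0$, be any unit speed ray from an interior point of $P$ to $x$. By Lemma~\ref{lemTile}, the ray crosses infinitely many mirrors, at times $t_1<t_2<\cdots$ tending to infinity.

Between the times $t_k$ and $t_{k+1}$ the ray lies in a tile $w_kP$, where
\[
w_k=s_{r_1}s_{r_2}\cdots s_{r_k}
\]
and each $H_{r_i}$ is a face of $P$. We choose the sign of $r_i\in\pm R$ so that $\langle\,\cdot\,,r_i\rangle\le0$ on $P$. The ray enters $w_kP$ through $w_kH_{r_k}$ and leaves it through $w_kH_{r_{k+1}}$. Put
\[
\varepsilon_k=\begin{cases}
t_{k+1}-t_k &\text{if the pair } H_{r_k},H_{r_{k+1}} \text{ is integral};\\
t_{k+1}-t_k-\log m&\text{otherwise.}
\end{cases}
\]
Since $R$ is separated, $\varepsilon_k\ge0$. Let $j_k$ be the number of indices $i<k$ for which the pair $H_{r_i},H_{r_{i+1}}$ is not integral, and set
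\[
y_k=m^{\,j_k+1}\,w_k^{-1}x\,.
\]

\begin{lem}\label{lemHeight}
Each $y_k$ lies in $L$. The integers $\langle y_k,r_k\rangle$ are non-zero and bounded, and $\sum\varepsilon_k<\infty$.
\end{lem}

\begin{proof}
Cut the word $w_k$ at each of its $j_k$ non-integral consecutive pairs. In each of the resulting $j_k+1$ blocks, group the letters two at a time. This shows that the block is an element of $G_\Z$, possibly followed by one reflection. So $m$ times the inverse of the block is integral, and therefore $y_k\in L$.

The ray meets the mirror $w_kH_{r_k}$ without lying in it. Thus $x$ is not on the boundary of this mirror, and $\langle y_k,r_k\rangle\ne0$. Now apply \eqref{eqHoro} at the point $w_k^{-1}z(t_k)$ of $H_{r_k}$, and then use \eqref{eqRay}:
\[
\begin{aligned}
1\le|\langle y_k,r_k\rangle|
&\le m^{\,j_k+3/2}\,e^{-t_k}\,|\langle x,z(0)\rangle|\\
&= m^{3/2}\,e^{-t_1}\,|\langle x,z(0)\rangle|\;e^{-(\varepsilon_1+\cdots+\varepsilon_{k-1})}\,.
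\end{aligned}
\]
Both remaining claims follow.
\end{proof}

\begin{lem}\label{lemPeriodic}
The point $x$ is fixed by a hyperbolic element of $\Gamma$.
\end{lem}

\begin{proof}
The Gram matrix of $(y_k,r_k)$ is $\left(\begin{smallmatrix}0&a\\a&2m\end{smallmatrix}\right)$, where $a=\langle y_k,r_k\rangle$ takes finitely many values, all non-zero. By Lemma~\ref{lemFinite}, there are $k<l$ and $\delta\in\Delta$ with $\delta y_k=y_l$ and $\delta r_k=r_l$. The chambers $\delta P$ and $P$ both have $H_{r_l}$ as a face, and they lie on the same side of it. Hence $\delta\in\Delta_P$.

Therefore $\gamma=w_l\,\delta\,w_k^{-1}$ belongs to $\Gamma$. It fixes the point $x$, and it sends the $k$th mirror crossed by the ray to the $l$th. With $x$ at infinity, $\gamma$ is a Euclidean similarity, and these two mirrors are disjoint hemispheres met by one vertical line. One hemisphere thus encloses the other, and their radii differ. So the ratio of $\gamma$ is not one, and $\gamma$ is hyperbolic.
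\end{proof}

\subsection{Proof of Proposition~\ref{propCusps}}
Suppose first that $H_r$, $H_{r'}$ is a critical pair of faces. Then $s_rs_{r'}\in\Gamma$ translates their common perpendicular by $2\log m$. The endpoints of this geodesic are the eigenlines of a rational matrix for the simple eigenvalues $m^{2}$ and $m^{-2}$. They are therefore rational, the element is special, and they are not cusps.

By \eqref{eqDist}, a critical pair has $|\langle r,r'\rangle|=m^2+1>2m$, so its Gram matrix is invertible. Choose the signs of $r$ and $r'$ as above. An element of $\Delta$ carrying one such pair of vectors to another preserves $P$, as in the proof of Lemma~\ref{lemPeriodic}. Lemma~\ref{lemFinite} now shows that there are finitely many $\Delta_P$-orbits of critical pairs of faces.

Conversely, let $x$ be a rational point that is not a cusp. By Lemma~\ref{lemPeriodic}, it is the attracting fixed point of a hyperbolic $\gamma\in\Gamma$. By Lemma~\ref{lemTile}, the axis of $\gamma$ lies in no mirror. After applying an element of $W$, we may therefore take the ray $z(t)$ along this axis.

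There is then $j\ge1$ such that, for every $k$, the element $\gamma$ sends the $k$th mirror crossed to the $(k+j)$th, and sends $w_kP$ to $w_{k+j}P$. The element $w_{k+j}^{-1}\gamma w_k$ lies in $\Delta_P\subset G_\Z$, and it carries the pair $H_{r_k},H_{r_{k+1}}$ to the pair $H_{r_{k+j}},H_{r_{k+j+1}}$. Hence $\varepsilon_{k+j}=\varepsilon_k$.

By Lemma~\ref{lemHeight}, every $\varepsilon_k$ must vanish. As $t_2>t_1$, the pair $H_{r_1},H_{r_2}$ is non-integral and $t_2-t_1=\log m$. So this pair is critical, and the axis of $w_1^{-1}\gamma w_1$ realizes the distance between its two members. This axis is their common perpendicular, and it ends at $w_1^{-1}x$. \qed

\section{Explicit examples}\label{secExamples}

\subsection{Five hemispheres}
For integers $u$ and $k\ge1$, let
\[
e(u,k)=(1,\,u^2-k,\,u,\,0,\dots,0)\in L\,.
\]
Then $q(e(u,k))=k$, and
\[
\langle e(u,k),e(u',k')\rangle=k+k'-(u-u')^2\,.
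\]
The hyperplane of $e(u,k)$ is the hemisphere of radius $\sqrt k$ centered at $(u,0,\dots,0)$.

Fix $m\ge2$ and an integer $b\ge m+1$ prime to $m$. Put
\[
e_1=e(0,m),\quad e_2=e(b,m),\quad e_i=e((i-1)b,1)\ \text{ for } i=3,4,5\,.
\]
Write $H_i$ and $s_i$ for the corresponding hyperplanes and reflections. The last three reflections lie in $G_\Z$. Since $b>2\sqrt m$, the five closed half-balls are pairwise disjoint.

We have $b^2-2m\ge m^2+1$, with equality only for $b=m+1$. We also have $b^2-m-1>m+1$. Thus \eqref{eqDist} gives
\begin{equation}\label{eqFar}
\begin{aligned}
\dist(H_1,H_2)&\ge\log m\,,&&\text{with equality exactly when } b=m+1\,;\\
\dist(H_i,H_j)&>\tfrac12\log m\,,&&\text{for } i\le2<j\,.
\end{aligned}
\end{equation}
Furthermore,
\begin{equation}\label{eqTrace}
\operatorname{tr}(s_1s_2)=n-3+\Big(\frac{b^2}{m}-2\Big)^2,
\end{equation}
a fraction with denominator $m^2$.

Choose one point on each $H_i$, and let $C$ be the convex hull of these five points. Choose a multiple $N$ of $m^2$ so large that the following hold.
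\begin{itemize}
\item[(i.)] $N>2|\langle e_i,e_j\rangle|$ for all $i,j$.
\item[(ii.)] The finitely many $r\in L$ with $q(r)\in\{1,m\}$ and $H_r\cap C\neq\emptyset$ are pairwise incongruent modulo $N$.
\end{itemize}
Let $\Delta(N)$ be the principal congruence subgroup of level $N$ of $G_\Z$, and let $R_i=\Delta(N)\,e_i$. The use of congruences to keep hyperplanes apart goes back to Millson \cite{Mil}.

\begin{lem}\label{lemApart}
Let $r\in R_i$ and $r'\in R_j$.
\begin{enumerate}
\item If $i\ne j$, then $\dist(H_r,H_{r'})\ge\dist(H_i,H_j)>0$.
\item If $i=j$, then $H_r$ and $H_{r'}$ are equal or disjoint, and $s_rs_{r'}\in G_\Z$.
\item If $H_r$ meets $C$, then $r=e_i$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\langle r,r'\rangle\equiv\langle e_i,e_j\rangle \bmod N$, so (i.) gives $|\langle r,r'\rangle|\ge|\langle e_i,e_j\rangle|$. The geometric claims in (1) and (2) follow from \eqref{eqDist}. The integrality in (2) is Lemma~\ref{lemCongruent} when $i\le2$, and is clear when $i>2$. Part (3) follows from (ii.).
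\end{proof}

\begin{rem}
The question of Long and Reid is already answered at this point. The system $R_1\cup R_2$ is separated, and its chamber containing $C$ has $H_1$ and $H_2$ as faces. The mirror lattice is non-arithmetic by \eqref{eqTrace}. If $b>m+1$ there is no critical pair, so every rational point is a cusp. For example, one may take hemispheres of radius $\sqrt2$ centered at $0$ and $5$. If they are centered at $0$ and $3$ instead, then both reflections exchange the points $1$ and $2$, and these are no longer cusps.
\end{rem}

\subsection{Many lattices from one configuration}
Let $Q$ be the chamber of $R_3\cup R_4\cup R_5$ that contains $C$. By Lemma~\ref{lemApart}, it has $H_3,H_4,H_5$ among its faces, and it contains $H_1$ and $H_2$ in its interior. Let
\[
\Theta=W_Q\rtimes\Delta(N)_Q
\]
be its mirror lattice. This lattice is contained in $G_\Z$, and so has finite index there.

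The subgroup $F=\langle s_3,s_4,s_5\rangle$ of $\Theta$ is a free product of three groups of order two. The faces $H_3,H_4,H_5$ lie in three distinct $\Delta(N)_Q$-orbits. Let $\Theta_0$ be generated by $\Delta(N)_Q$ together with the reflections in those faces of $Q$ that lie in none of these orbits. Then $\Theta=\langle F,\Theta_0\rangle$.

Define a retraction $\psi:\Theta\to F$ as follows. It is trivial on the generators of $\Theta_0$, and for $i=3,4,5$ it sends the reflection in any face of the orbit of $H_i$ to $s_i$. This is well defined, because $W_Q$ is a free product and $\Delta(N)_Q$ permutes its factors within orbits.

For a subgroup $A$ of finite index in $F$, put
\[
\Delta_A=\psi^{-1}(A)\,,\qquad R_A=\Delta_A\,\{e_1,e_2\}\,.
\]

\begin{lem}\label{lemSeparated}
The system $R_A$ is separated. If $b>m+1$ it has no critical pair. Its only walls meeting $C$ are $H_1$ and $H_2$.
\end{lem}

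\begin{proof}
A wall $\theta H_i$ of $R_A$ lies in the interior of the tile $\theta Q$. The stabilizer of $Q$ in $\Theta$ is $\Delta(N)_Q$, which lies in $\ker\psi$. We thus have the following description, for any $\theta\in\Theta$.
\begin{itemize}
\item[$(*)$] The tile $\theta Q$ meets a wall of $R_A$ only if $\psi(\theta)\in A$. Each such wall is $\theta H_r$ for some $r\in R_1\cup R_2$ with $H_r\subset\mathrm{int}\,Q$.
\end{itemize}
By Lemma~\ref{lemApart}, two distinct walls in the same tile are disjoint. They either form an integral pair or are at distance at least $\dist(H_1,H_2)$.

By the same lemma and \eqref{eqFar}, each wall is at distance greater than $\frac12\log m$ from the boundary of its tile. Hence two walls in different tiles are at distance greater than $\log m$. This proves the first two claims. The last follows from $(*)$ and Lemma~\ref{lemApart}(3).
\end{proof}

Let $P_A$ be the chamber of $R_A$ containing $C$, and let $\Gamma_A$ be the mirror lattice of $(\Delta_A,R_A,P_A)$. Both $H_1$ and $H_2$ are faces of $P_A$. By Lemma~\ref{lemLattice} and \eqref{eqTrace}, the denominator primes of $\Gamma_A$ are exactly the primes dividing $m$. Since $\Gamma_A$ has cusps or special hyperbolic elements, by Proposition~\ref{propCusps}, and an arithmetic lattice has neither denominator primes nor the eigenvalue $m^2$, it is non-arithmetic. Also,
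\begin{equation}\label{eqVol}
\covol\Gamma_A\le[F:A]\,\covol\Theta\,.
\end{equation}

Let $\Pi_0$ be the stabilizer of the vector $e_1$ in $\Delta(N)$.

\begin{lem}\label{lemContains}
The lattice $\Gamma_A$ contains $\Pi_0$ and $A$. It also contains $f\Theta_0f^{-1}$ for each $f\in F\setminus A$.
\end{lem}

\begin{proof}
We show that each of these groups lies in $\Delta_A$ and preserves $P_A$.

The group $\Pi_0$ preserves $H_1\subset\mathrm{int}\,Q$, so it lies in $\Delta(N)_Q\subset\Delta_A$. It preserves each side of the face $H_1$, and therefore preserves $P_A$.

Let $C'$ be $C$ with its vertices on $H_1$ and $H_2$ removed. This set is convex, and it meets $s_iC'$ for $i=3,4,5$. So $F\cdot C'$ is connected. By $(*)$ and Lemma~\ref{lemApart}(3), it meets no wall of $R_A$, and thus lies in the interior of $P_A$. Since $A\subset\Delta_A$ preserves $F\cdot C'$, it preserves $P_A$.

Finally, let $f\in F\setminus A$. Each generator of $\Theta_0$ sends $Q$ to itself or to an adjacent tile, so $f\Theta_0\cdot Q$ is connected. By $(*)$ it meets no wall of $R_A$. It contains $fC'$, and so lies in the interior of $P_A$. It is preserved by $f\Theta_0f^{-1}$, which lies in $\ker\psi\subset\Delta_A$.
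\end{proof}

\begin{lem}\label{lemDistinct}
If $A\ne A'$ have the same prime index in $F$, then $\Gamma_A$ and $\Gamma_{A'}$ have different commensurators.
\end{lem}

\begin{proof}
Subgroups of prime index are maximal, so $A$ and $A'$ generate $F$. By Lemma~\ref{lemContains}, a common commensurator would contain $F$, hence $\Theta_0$, and hence the arithmetic lattice $\Theta$. But the commensurator of $\Gamma_A$ is a non-arithmetic lattice.
\end{proof}

\begin{lem}\label{lemDense}
The Zariski closure of $\Pi=\langle s_1,s_2,s_3,\Pi_0\rangle$ contains the identity component of $G$.
\end{lem}

\begin{proof}
For $n=2$ the three reflections generate a non-elementary discrete group, and this suffices. For $n\ge3$, the group $\Pi_0$ is a lattice in the isometry group of $H_1$. By Borel's density theorem, the Lie algebra of the closure of $\Pi$ contains $\mathfrak{so}(e_1^\perp)$. This is a maximal subalgebra of $\mathfrak{so}(n,1)$. Its conjugate by $s_2$ is also contained in that Lie algebra, and is different because $s_2H_1\ne H_1$.
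\end{proof}

\subsection{Proofs of Theorems~\ref{main} and~\ref{thmSpecial}}
We first count commensurability classes, for any fixed $m$ and $b$ as above.

Let $d$ be an odd prime. Let $F$ act on $\Z/d\Z$, with $s_3$ acting by $u\mapsto-u$, with $s_4$ acting by $u\mapsto1-u$, and with $s_5$ acting by an arbitrary involution. The action is transitive, so the stabilizer $A$ of $0$ has index $d$. It contains $s_3$.

Different involutions give different subgroups $A$, because a bijection that fixes $0$ and commutes with $u\mapsto u+1$ is the identity. We thus obtain at least $(\frac{d-1}{2})!$ subgroups. For each of them $\Gamma_A\supset\Pi$, by Lemma~\ref{lemContains}.

Consider those $\Gamma_A$ that lie in one commensurability class. Their commensurators are conjugates of a single lattice, whose covolume is at most $d\,\covol\Theta$ by \eqref{eqVol}. These conjugates all contain $\Pi$, and they are distinct by Lemma~\ref{lemDistinct}. By Lemma~\ref{lemDense} and Theorem~\ref{thmConj} of the Appendix, there are at most $\kappa\,d\,\covol\Theta$ of them, with $\kappa$ independent of $d$. The number of commensurability classes is therefore at least
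\begin{equation}\label{eqCount}
\frac{(\frac{d-1}{2})!}{\kappa\,d\,\covol\Theta}\,.
\end{equation}

For Theorem~\ref{main}, let $m$ be the product of the prescribed primes, and let $b=2m+1$. By Lemma~\ref{lemSeparated} and Proposition~\ref{propCusps}, the cusps of each $\Gamma_A$ are exactly the rational points.

Fix an odd prime not dividing $m$, and intersect each $\Gamma_A$ with the principal congruence subgroup of that level in $\mathrm{GL}(n+1,\Z[1/m])$. The resulting lattices are torsion-free and orientation-preserving, and their cusps and commensurability classes are unchanged. Their covolumes are at most $vd$, for a constant $v$ independent of $d$. Given a large $V$, choose a prime $d$ between $V/(2v)$ and $V/v$. By Stirling's formula, \eqref{eqCount} exceeds $V^{cV}$ for a suitable $c>0$. This proves Theorem~\ref{main}, and with it Corollary~\ref{corBianchi}.

For Theorem~\ref{thmSpecial}, take any $m\ge2$ and $b=m+1$. Each $\Gamma_A$ lies in $G_\Q$, which commensurates $G_\Z$. The faces $H_1,H_2$ form a critical pair, by \eqref{eqFar} and \eqref{eqTrace}. Proposition~\ref{propCusps} gives the asserted description of the cusps, and \eqref{eqCount} gives infinitely many classes. \qed

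\section{Integrality restriction}\label{secIntegral}

Arnoux and Schmidt point out that integrality constrains the cusps of a Hecke group, by way of the class number. Integrality is also the constraint in our setting. The following standard argument shows that the set of primes in Theorem~\ref{main} cannot be empty.

\begin{prop}
Let $\Gamma$ be a lattice whose cusps are the rational points. If $\Gamma$ has no denominator prime, then it is commensurable with $G_\Z$.
\end{prop}

\begin{proof}
Each $\gamma\in\Gamma$ permutes the rational isotropic lines, and these include a projective frame. So $\gamma$ is a real multiple $\lambda\gamma'$ of a rational matrix. Since $\gamma$ preserves $q$, we have $\lambda^2\in\Q$. The resulting homomorphism $\Gamma\to\R^\times/\Q^\times$ has an image of exponent at most two. As $\Gamma$ is finitely generated, its kernel $\Gamma'=\Gamma\cap G_\Q$ has finite index.

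By hypothesis, the traces of the elements of $\Gamma'$ are integers. By the theorems of Borel and Burnside, $\Gamma'$ contains a basis of the full matrix algebra. The $\Z$-span of $\Gamma'$ lies in the $\Z$-span of the dual basis for the trace form, and so has bounded denominators. Hence $\Gamma'\cdot L$ generates a $\Gamma'$-invariant $\Z$-lattice in $\Q^{n+1}$. The stabilizer of this $\Z$-lattice in $G$ is commensurable with $G_\Z$, and it contains $\Gamma'$ with finite index.
\end{proof}

\section*{Appendix: Conjugates of a Lattice Containing a Given Group}

The following estimate is a variant of familiar arguments of Kazhdan--Margulis and H.-C.~Wang, for which see \cite{Rag}. We include a proof. Let $G^\circ$ be the identity component of $G$, and let $\mathfrak g$ be its Lie algebra, which is simple. We normalize Haar measure on $G$ so that $\Lambda\backslash G$ has volume $\covol\Lambda$ for every lattice $\Lambda$.

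\begin{thm}\label{thmConj}
Let $\Pi$ be a subgroup of $G$ whose Zariski closure contains $G^\circ$. There is a constant $\kappa$ such that, for every lattice $\Lambda$, at most $\kappa\,\covol\Lambda$ conjugates of $\Lambda$ contain $\Pi$.
\end{thm}

Choose a finite set $E\subset\Pi$ such that $\Ad(E)$ and $\Ad(\Pi)$ have the same linear span in $\mathrm{End}(\mathfrak g)$. This span contains $\Ad(G^\circ)$. Since $\mathfrak g$ is simple, the vectors $\Ad(\gamma)X$, $\gamma\in E$, span $\mathfrak g$ whenever $X\ne0$. Also, an element of $G$ commuting with $E$ centralizes $G^\circ$, and so is trivial.

\begin{lem}\label{lemUniform}
There is a neighborhood $U_0$ of the identity that meets trivially every discrete subgroup of $G$ containing $\Pi$.
\end{lem}

\begin{proof}
By the theorem of Zassenhaus and Kazhdan--Margulis \cite[Theorem 8.16]{Rag}, the identity has a neighborhood $Z$ whose intersection with any discrete subgroup lies in a connected nilpotent Lie subgroup. Take $U_0$ to be the exponential of a small ball of $\mathfrak g$, so that $\gamma U_0\gamma^{-1}\subset Z$ for all $\gamma\in E$.

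Suppose that a discrete group contains $\Pi$ and an element $u=\exp X\ne1$ of $U_0$. The elements $\gamma u\gamma^{-1}$, $\gamma\in E$, then lie in a connected nilpotent subgroup. Their adjoints preserve its Lie algebra $\mathfrak n\neq0$. If the ball is small enough, taking logarithms shows that each $\Ad(\gamma)X$ normalizes $\mathfrak n$. These vectors span $\mathfrak g$, so $\mathfrak n$ is a non-zero nilpotent ideal. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmConj}]
Choose a symmetric open neighborhood $U$ of the identity such that $u\gamma u^{-1}\gamma^{-1}\in U_0$ for all $u\in U^2$ and $\gamma\in E$. Let
\[
Y=\{g\in G : \Pi\subset g^{-1}\Lambda g\}\,.
\]
This set is invariant under left multiplication by $\Lambda$, and the number of conjugates in question is at most $|\Lambda\backslash Y|$.

Suppose that $g$ and $gu$ both lie in $Y$, with $u\in U^2$. Then $g^{-1}\Lambda g$ contains both $\Pi$ and $u\Pi u^{-1}$. By Lemma~\ref{lemUniform}, $u$ commutes with $E$, and so $u=1$. The sets $gU$, $g\in Y$, are therefore pairwise disjoint. Hence $|\Lambda\backslash Y|\cdot\mathrm{vol}(U)\le\covol\Lambda$, and we may take $\kappa=1/\mathrm{vol}(U)$.
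\end{proof}

\end{document}
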